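\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\idiv}{\operatorname{div}^{-1}}

\begin{document}

\title[Weak solutions of planar ideal MHD]{Global weak solutions with prescribed energy\\ for two-dimensional ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that ideal MHD on the two-dimensional torus has global weak solutions for every initial datum of finite energy. They are strongly continuous in $L^2$, and their energy can be prescribed and kept arbitrarily close to its initial value. A dense set of data admits infinitely many solutions that conserve the energy and infinitely many that dissipate it.
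\end{abstract}

\maketitle

\section{Introduction}

We study the equations of \emph{ideal magnetohydrodynamics} (MHD) for a velocity $u$ and a magnetic field $b$ on $\TT^2=\RR^2/\mathbb Z^2$:
\begin{gather}
\partial_t u+\div(u\otimes u-b\otimes b)+\nabla p=0, \label{mom}\\
\partial_t b+\div(b\otimes u-u\otimes b)=0, \label{ind}\\
\div u=\div b=0. \label{div}
\end{gather}
They describe an incompressible, inviscid and perfectly conducting fluid. Smooth solutions conserve the \emph{energy}
\[
\E(t):=\int_{\TT^2}\big(|u|^2+|b|^2\big)\,dx .
\]
If $b=\nabla^\perp\psi$, the induction equation \eqref{ind} is the continuity equation $\partial_t\psi+\div(\psi u)=0$.

Smooth solutions exist for a short time \cite{Sch88}. The energy bound does not allow one to pass to the limit in the quadratic terms of \eqref{mom}. To our knowledge, the existence of global weak solutions has remained open, even for smooth data.

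For the Euler equations ($b=0$) this difficulty was overcome by convex integration \cite{DS09,DS10}. Wiedemann \cite{Wie11} obtained global weak solutions for all $L^2$ data, with a jump of the energy at $t=0$. Sz\'ekelyhidi and Wiedemann \cite{SW12} obtained non-uniqueness under the energy inequality for a dense set of data. Existence under the energy inequality for all data is the subject of the recent preprint \cite{Adm26}; see also \cite{CZZ26}. For MHD in three dimensions, convex integration was carried out in \cite{FLS21,BBV20,FLS24,EPP25}. The earlier examples of \cite{BLN15} depend on two variables only, but their magnetic field is orthogonal to the plane of the flow.

The planar system is more rigid. Faraco, Lindberg and Sz\'ekelyhidi \cite{FL18,FLS21} showed that $\int\psi^2\,dx$ is conserved by all weak solutions of finite energy and by their weak limits. In particular, no solution with $b\not\equiv0$ has compact support in time. Moreover, the $\Lambda$-convex hull of the constraint set has empty interior \cite{FL18}, so the usual framework does not apply.

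We show that the momentum equation is nevertheless completely flexible. For every datum of finite energy and every $\eps>0$ we construct infinitely many global weak solutions, strongly continuous in $L^2$ up to $t=0$, with a prescribed energy profile satisfying $\E(t)\le\E(0)+\eps$ (Theorem~\ref{t:exist}). For a dense set of data we construct infinitely many solutions with constant energy and infinitely many with strictly decreasing energy (Theorem~\ref{t:wild}). We do not obtain the exact inequality $\E(t)\le\E(0)$ for every datum.

Our starting point is the scheme of Crippa, Gusev, Spirito and Wiedemann \cite{CGSW15} for the continuity equation. They treat the velocity as an unknown, freeze the data of the problem on small cells, insert localized waves, and use Baire's theorem to saturate a prescribed energy. Here the continuity equation for $\psi$ cannot be relaxed, so our waves are flows that act on $b$ and return to the identity (\S\ref{s:frame}). The main new point is the way they produce an arbitrary stress. We first bend the field lines into a zigzag along the two principal axes of the stress, and then let the fluid stream back and forth along each leg. The subsolutions needed for general data come from a damping which is small in $L^1$ but controls the strain in $L^1_tL^\infty_x$ (\S\ref{s:app}).

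Some further ideas are borrowed. Volume-preserving deformations were used to keep \eqref{ind} exact in three dimensions in \cite{EPP25}. Grids shifted in time, and the saturation of the energy on one time slice, come from \cite{DS10}. The Gronwall argument in Lemma~\ref{l:damped} is modelled on the proof of weak-strong uniqueness in \cite{BDS11}.

\section{Differential inclusions with a frozen-in field}\label{s:frame}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(\TT^2)$, and $\|\cdot\|_1$ for the $L^1$ norm. Let $L^2_\sigma$ be the space of divergence-free fields in $L^2$, with arbitrary mean, and let $Z:=L^2_\sigma\times L^2_\sigma$. Let $C_w$ be the space of weakly continuous maps $z=(u,b)\colon[0,\infty)\to Z$, with the topology of locally uniform weak convergence. A \emph{weak solution} is an element of $C_w$ which solves \eqref{mom}, \eqref{ind} in distributions on $(0,\infty)\times\TT^2$, for some distribution $p$. Its initial datum is $z(0)$.

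We identify $\RR^2$ with $\CC$, and a traceless symmetric matrix $A$ with the number $2(A_{11}+iA_{12})$. The traceless parts of $v\otimes v$ and $v\otimes w+w\otimes v$ are then the complex products $v^2$ and $2vw$, and $|A|$ is the trace norm. Multiples of the identity are absorbed in the pressure. \emph{Parallel} means linearly dependent over $\RR$.

For a vector field $f$ of zero mean we put
\[
\idiv f:=\nabla g+\nabla g^T-(\div g)I,\qquad\text{where }\Delta g=f .
\]
This matrix field is traceless and symmetric, has zero mean and divergence $f$, and satisfies $\|\idiv f\|\le C\|f\|_{H^{-1}}$.

For an area-preserving diffeomorphism $Y$ we write $Y_*\beta:=(\nabla Y\,\beta)\circ Y^{-1}$. With $\nabla^\perp=(-\partial_2,\partial_1)$ one has $Y_*\nabla^\perp\psi=\nabla^\perp(\psi\circ Y^{-1})$.

\begin{definition}[Subsolutions]
A \emph{subsolution} is a pair $(z,S)$, where $z=(u,b)\in C_w$ and $S$ is a continuous field of traceless symmetric matrices on $(0,\infty)\times\TT^2$, such that
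\begin{itemize}
\item $u\in C((0,\infty);C^\infty(\TT^2))$ and $\partial_tu+\div S+\nabla p=0$ for some $p$;
\item $b(t)=(X_{s,t})_*b(s)$ for $0<s<t$, where $X_{s,t}$ is the flow of $u$ from time $s$ to time $t$.
\end{itemize}
Its \emph{defect} and its \emph{generalized energy} are
\[
R:=S-u^2+b^2,\qquad \G(t):=\E(t)+12\,\|R(t)\|_1 .
\]
Given a continuous $e\colon[0,\infty)\to\RR$, we call the subsolution \emph{strict} if $\G<e$ on $(0,\infty)$.
\end{definition}

A subsolution satisfies \eqref{ind} exactly, although $b$ is only square integrable. The functions $z$, $\E$ and $\G$ are continuous for $t>0$, the first one strongly. The result of this section is the following.

\begin{theorem}\label{t:ci}
Let $e\colon[0,\infty)\to\RR$ be continuous and let $(\bar z,\bar S)$ be a strict subsolution. Then there are infinitely many weak solutions $z$ with
\[
z(0)=\bar z(0),\qquad \E(t)=e(t)\quad\text{for every }t>0,
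\]
and $\bar z$ is a limit in $C_w$ of such solutions. They belong to $C((0,\infty);Z)$, and to $C([0,\infty);Z)$ if $e(0)=\|\bar z(0)\|^2$.
\end{theorem}

\subsection{Geometric preliminaries}

A velocity oscillation that is parallel to the magnetic field does not stretch it. The first lemma splits a field $\beta$ into two values, at each of which such an oscillation produces a given stress $\Sigma$.

\begin{lemma}[Geometric lemma]\label{l:geom}
Let $\beta,\Sigma\in\CC$. Suppose that either $\beta=0$, or $\Sigma\neq0$ and $\beta^2/\Sigma\notin\RR$. Then there are $\theta_1,\theta_2\ge0$ with $\theta_1+\theta_2=1$ and $\beta_1,\beta_2,w_1,w_2\in\CC$ such that
\begin{itemize}
\item $\beta=\theta_1\beta_1+\theta_2\beta_2$;
\item $w_j$ is parallel to $\beta_j$, and $w_j^2-\beta_j^2=\Sigma$;
\item $\sum_j\theta_j\big(|\beta_j-\beta|^2+|w_j|^2\big)\le12\,|\Sigma+\beta^2|$.
\end{itemize}
If $\beta=0$, then $\beta_1=\beta_2=0$ and $\theta_1=1$. Otherwise $\theta_1\theta_2>0$ and $\beta$ is not parallel to $\beta_1-\beta_2$.
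\end{lemma}

\begin{proof}
If $\beta=0$, take $w_1=w_2=\sqrt\Sigma$. Otherwise, after a rotation and a reflection, $\Sigma=-\rho^2$ and $\beta=a_1+ia_2$ with $\rho,a_1,a_2>0$. Put
\[
m:=\max\{a_1,\rho\}+a_2,\qquad \theta_1:=\frac{a_1}{m},\qquad\theta_2:=\frac{m-a_1}{m},\qquad n:=\frac{a_2}{\theta_2}\le m,
\]
and
\[
\beta_1:=m,\qquad\beta_2:=in,\qquad w_1:=\sqrt{m^2-\rho^2},\qquad w_2:=i\sqrt{n^2+\rho^2}.
\]
Only the inequality needs to be checked. Let $d:=|\Sigma+\beta^2|=|\beta-\rho|\,|\beta+\rho|$. We have $m\le\sqrt2\,|\beta+\rho|$, and both $m-a_1$ and $m-\rho$ are at most $|a_1-\rho|+a_2\le\sqrt2\,|\beta-\rho|$. Hence $m^2\theta_2=m(m-a_1)\le2d$ and $m(m-\rho)\le2d$. It follows that each of
\[
\sum_j\theta_j|\beta_j-\beta|^2=\theta_1\theta_2(m^2+n^2),\qquad\theta_1(m^2-\rho^2),\qquad\theta_2(n^2+\rho^2)
\]
is at most $4d$.
\end{proof}

\begin{definition}[Pulses]
A \emph{pulse} in a bounded open set $\Omega\subset\RR^2$ is a function $h\in C_c^\infty((0,1)\times\Omega)$ such that the flow $Y_s$ of $v:=\nabla^\perp h$, with $Y_0=\id$, satisfies $Y_1=\id$. Given a constant vector $\beta$, we write $c(s,\cdot):=(Y_s)_*\beta$.
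\end{definition}

Pulses replace the localized plane waves of \cite{CGSW15}. Let $Q:=(0,1)^2$.

\begin{lemma}\label{l:pulse}
For all $M\in SL(2,\RR)$, $\beta,\Sigma\in\CC$ and $\eta>0$ there is a pulse in $Q$ such that
\begin{gather}
\max|\partial_sh|<\eta,\label{p1}\\
\max_{s\in[0,1]}\int_Q\big(|Mv|^2+|M(c-\beta)|^2\big)\,dy<12\,|\Sigma+(M\beta)^2|+\eta,\label{p2}\\
\int_0^1\!\!\int_Q\big|\Sigma-(Mv)^2+(Mc)^2\big|\,dy\,ds<\eta.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
The change of variables $y\mapsto My$ reduces the statement to the case $M=I$, with $Q$ replaced by an open set $\Omega$ of area one. After an arbitrarily small change of $\Sigma$ we can apply Lemma~\ref{l:geom}. Let $\kappa>0$ be small. The constants in $O(\kappa)$ below depend only on $\beta$ and $\Sigma$. Fix $\alpha\in C_c^\infty((0,1);[0,1])$ with $\alpha=1$ on $[\kappa,1-\kappa]$.

\emph{Step 1: bending the field lines.} If $\beta=0$, put $K:=0$, $\Omega_1:=\Omega$ and $\Omega_2:=\emptyset$. Otherwise let $\xi$ be a unit vector such that $\tau:=i\xi$ is parallel to $\beta_1-\beta_2$. Then $\beta\cdot\xi\ne0$, so
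\[
\beta_j=\beta+g_j(\beta\cdot\xi)\tau,\qquad\text{with } \theta_1g_1+\theta_2g_2=0 .
\]
Consider the $1$-periodic step function which equals $g_j$ on an interval of length $\theta_j$. It has zero mean, so a mollification of it has the form $G''$ with $G$ smooth and periodic. We can arrange that $G''=g_j$ on an interval of length at least $\theta_j-\kappa$. Choose $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on an open set $\Omega'$ with $|\Omega\setminus\Omega'|<\kappa$, and put
\[
K(y):=\lambda^{-2}\chi(y)\,G(\lambda y\cdot\xi).
\]
Let $V_t$, $t\in[0,1]$, be the flow of $\nabla^\perp K$. For large $\lambda$ we have
\[
|\alpha''K|+|\alpha'\nabla K|\le\kappa,\qquad|\nabla^2K|\le1+\max_j|g_j| .
\]
In particular $\nabla V_t$ is bounded independently of $\kappa$. Moreover $V_t$ moves points by $O(1/\lambda)$. Hence, on $\Omega'$ minus a boundary layer of that width,
\[
V_t(y)=y+t\lambda^{-1}G'(\lambda y\cdot\xi)\,\tau,\qquad (V_t)_*\beta=\beta+t\,G''(\lambda y\cdot\xi)(\beta\cdot\xi)\,\tau .
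\]
Fixing $\lambda$ large, we obtain
\begin{equation}\label{bend}
\int_\Omega|(V_t)_*\beta-\beta|^2\,dy\le\sum_j\theta_j|\beta_j-\beta|^2+O(\kappa)\qquad\text{for all }t\in[0,1].
\end{equation}
We also obtain disjoint open sets $\Omega_1,\Omega_2\subset\Omega$ with $|\Omega_j|=\theta_j+O(\kappa)$ and $(V_1)_*\beta=\beta_j$ on $\Omega_j$.

\emph{Step 2: streaming along the field lines.} On $\Omega_j$ use positively oriented orthonormal coordinates $(y_1,y_2)$ in which $\beta_j$ and $w_j$ are real multiples of the first basis vector $e_1$. Let $F$ be smooth and $1$-periodic, with $|F'|\le1$ everywhere and $|F'|=1$ outside a subset of $[0,1]$ of measure $\kappa$. Let $\chi_j\in C_c^\infty(\Omega_j;[0,1])$ be equal to $1$ outside a subset of $\Omega_j$ of measure at most $\kappa$. For $\mu\ge1$ put
\[
L_j(y):=\mu^{-1}|w_j|\,\chi_j(y)F(\mu y_2),\qquad L:=L_1+L_2 .
\]
On $\Omega_j$ we have $\nabla^\perp L=-|w_j|\chi_jF'(\mu y_2)e_1+O(1/\mu)$. Let $W_t$ be the flow of $\nabla^\perp L$. It preserves each $\Omega_j$ and is the identity elsewhere. In the variables $(\zeta_1,\zeta_2)=(y_1,\mu y_2)$ it solves
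\[
\dot\zeta_1=-|w_j|\big(\chi_jF'(\zeta_2)+\mu^{-1}\partial_2\chi_j\,F(\zeta_2)\big),\qquad\dot\zeta_2=|w_j|\,\partial_1\chi_j\,F(\zeta_2),
\]
where $\chi_j$ and its derivatives are evaluated at $(\zeta_1,\zeta_2/\mu)$. The right-hand side is Lipschitz uniformly in $\mu$. So in these variables the differential of the flow tends to $I$ as $t\to0$, uniformly in $\mu$. Since
\[
\nabla W_t\,e_1=\Big(\frac{\partial\zeta_1(t)}{\partial\zeta_1(0)},\ \frac1\mu\frac{\partial\zeta_2(t)}{\partial\zeta_1(0)}\Big),
\]
there is $t_*>0$, \emph{independent of $\mu$}, such that
\begin{equation}\label{stream}
|(W_t)_*\beta_j-\beta_j|\le\kappa\quad\text{on }\Omega_j,\qquad\text{for }|t|\le t_* .
\end{equation}

\emph{Step 3.} Choose a smoothed sawtooth $\sigma\in C_c^\infty((\kappa,1-\kappa))$ with $|\sigma|\le t_*$ and $|\sigma'|\le1$, such that $|\sigma'|=1$ outside a subset of $(0,1)$ of measure $3\kappa$. Define
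\[
h(s,y):=\alpha'(s)K(y)+\sigma'(s)L(y).
\]
The two terms act at different times, so $Y_s=W_{\sigma(s)}\circ V_{\alpha(s)}$, and $h$ is a pulse. Finally let $\mu$ be large. Then $|\partial_sh|\le2\kappa$. At all times $|v|\le|w_j|+\kappa$ on $\Omega_j$, and $|v|\le\kappa$ elsewhere. By \eqref{bend}, \eqref{stream} and Lemma~\ref{l:geom}, the left-hand side of \eqref{p2} is at most $12|\Sigma+\beta^2|+O(\kappa)$.

The integrand in \eqref{p3} is bounded independently of $\kappa$. Outside a subset of $(0,1)\times\Omega$ of measure $O(\kappa)$ we have $y\in\Omega_j$ for some $j$, $v=\pm w_j+O(\kappa)$ and $c=\beta_j+O(\kappa)$. There the integrand is $O(\kappa)$, because $w_j^2-\beta_j^2=\Sigma$. It remains to take $\kappa$ small.
\end{proof}

\subsection{Convex integration}

We now insert pulses into a subsolution, working in its Lagrangian coordinates.

\begin{lemma}[Perturbation lemma]\label{l:pert}
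Let $(z,S)$ be a subsolution, $0<t_1<t_2$, $I\subset(t_1,t_2)$ a compact set, and $\eta>0$. There are subsolutions $(z_k,S_k)$, equal to $(z,S)$ for $t\notin[t_1,t_2]$, such that $z_k\to z$ in $C_w$ and
\begin{enumerate}
\item[(a)] $\G_k\le\G+\eta$ on $(0,\infty)$;
\item[(b)] $\|R_k(t)\|_1\le\eta$ for $t\in I$;
\item[(c)] $\E_k\ge\E+\big|\int_{\TT^2}(R-R_k)\,dx\big|-\eta$ on $(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a finite family of pulses.} For $t\in[t_1,t_2]$ and $a\in\TT^2$ put
\[
X_t:=X_{t_1,t},\quad M(t,a):=\nabla X_t(a),\quad\Sigma(t,a):=(S-u^2)(t,X_t(a)),\quad\beta:=b(t_1).
\]
Then $M$ and $\Sigma$ are continuous, $b\circ X_t=M\beta$, and $R\circ X_t=\Sigma+(M\beta)^2$. Fix $\kappa>0$. Since $|R\circ X_t|\le C(1+|\beta|^2)$, there is $\Gamma>0$ such that
\begin{equation}\label{tail}
\int_A|R\circ X_t|\,da\le\kappa\qquad\text{whenever }|A|\le\|\beta\|^2/\Gamma^2 .
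\end{equation}
The set $\mathscr K$ of all triples $(M(t,a),\beta',\Sigma(t,a))$ with $|\beta'|\le\Gamma$ is compact. For a fixed pulse, the conditions \eqref{p1}--\eqref{p3} are open in the triple. So there is a finite family of pulses which contains, for each element of $\mathscr K$, a pulse satisfying \eqref{p1}--\eqref{p3} with $\kappa$ in place of $\eta$.

For these triples and pulses, the inner integral in \eqref{p3} is Lipschitz in $s$ with a uniform constant. Fix $N$ so large that its Riemann sums over $[0,1)$ with $N^2$ equally spaced nodes are all at most $2\kappa$.

\emph{Step 2: the perturbation.} Let $k$ be a large integer and $r:=1/(Nk)$. Divide $\TT^2$ into square blocks $B$ of side $1/k$. Divide each block into squares $a_{B,j}+rQ$, $0\le j<N^2$. Let $\beta^k$ be the function equal on each block to the average of $\beta$, so that $\beta^k\to\beta$ in $L^2$. Call a block \emph{good} if $|\beta^k|\le\Gamma$ on it. The other blocks have total area at most $\|\beta\|^2/\Gamma^2$.

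Let $B$ be good and let $n\ge0$ be an integer with $t_1+(n+2)r\le t_2$. Evaluate $(M,\beta^k,\Sigma)$ at time $t_1+nr$ and at the centre of $B$, and let $h_{B,n}$ be a pulse of our family for this triple. On each of the cylinders
\[
(t,a)=\big(t_1+r(n+jN^{-2}+s),\ a_{B,j}+ry\big),\qquad s\in[0,1),\ y\in Q,
\]
set $\mathbf h(t,a):=r\,h_{B,n}(s,y)$. These cylinders are disjoint. Set $\mathbf h:=0$ elsewhere. The flow $\mathbf Y_t$ of $\nabla^\perp\mathbf h$ is $a\mapsto a_{B,j}+rY_s(y)$ on each cylinder, and the identity elsewhere. For $t\in[t_1,t_2]$ define
\[
H:=\mathbf h\circ X_t^{-1},\qquad w:=\nabla^\perp H,\qquad u_k:=u+w,\qquad b_k:=(X_t\circ\mathbf Y_t)_*\beta .
\]
Since $w=(X_t)_*\nabla^\perp\mathbf h$, the flow of $u_k$ is $X_t\circ\mathbf Y_t$. Also $z_k=z$ at $t_1$ and $t_2$, and we put $z_k:=z$ at the remaining times. Thus $b_k$ is transported by $u_k$.

Below, $o(1)$ refers to $k\to\infty$ and is uniform in $t$. The field
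\[
f:=\partial_tw+u\cdot\nabla w+w\cdot\nabla u=\nabla^\perp(\partial_tH+u\cdot\nabla H)-\sum_i(\nabla^\perp u_i)\,\partial_iH+\nabla^\perp H\cdot\nabla u
\]
has zero mean. We have $|\partial_tH+u\cdot\nabla H|\le\kappa$ by \eqref{p1}, and $H=O(r)$. Therefore
\[
\|\idiv f\|_1\le C_0\kappa+o(1)
\]
with an absolute constant $C_0$. With $S_k:=S+2uw-\idiv f$, the pair $(z_k,S_k)$ is a subsolution, and its defect is
\begin{equation}\label{Rk}
R_k=S-u^2-w^2+b_k^2-\idiv f .
\end{equation}

\emph{Step 3: estimates.} Let $A(t)$ be the union of the squares which carry a cylinder at time $t$. Outside $X_t(A(t))$ we have $z_k=z$. On a cylinder,
\[
w\circ X_t=Mv(s,y),\qquad b_k\circ X_t=Mc(s,y)+M(\mathbf Y_t)_*(\beta-\beta^k),
\]
where $c=(Y_s)_*\beta^k$. The family of pulses is finite, so the last term is $o(1)$ in $L^2$. Replacing $M$ and $\Sigma$ by their frozen values also causes errors $o(1)$. Hence \eqref{p2} gives
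\begin{equation}\label{est1}
\|z_k-z\|^2\le12\int_{A(t)}|R\circ X_t|\,da+\kappa+o(1).
\end{equation}
At a given time, the cylinders over one block belong to at most two values of $n$. Their phases $s$ are distinct points of a grid of spacing $N^{-2}$. By \eqref{Rk} and the choice of $N$,
\begin{equation}\label{est2}
\|R_k\|_1\le\int_{\TT^2\setminus A(t)}|R\circ X_t|\,da+(4+C_0)\kappa+o(1).
\end{equation}
For $t\in I$ and large $k$, the set $A(t)$ covers all good blocks up to a null set. So (b) follows from \eqref{tail} and \eqref{est2} when $\kappa$ is small.

On each set $X_t(a_{B,j}+rQ)$, both $w$ and $b_k-b$ are rotated gradients of compactly supported $H^1$ functions, so they have zero mean. These sets have diameter $O(r)$, and $z_k-z$ is bounded in $L^2$ by \eqref{est1}. Hence $z_k\to z$ in $C_w$. Since $z([t_1,t_2])$ is compact in $Z$, we deduce
\[
\E_k=\E+\|z_k-z\|^2+o(1),\qquad\int_{\TT^2}b\,(b_k-b)\,dx=o(1).
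\]
The first relation, \eqref{est1} and \eqref{est2} give (a). Finally, \eqref{Rk} yields
\[
R-R_k=w^2-(b_k-b)^2-2b(b_k-b)+\idiv f .
\]
Integrating over $\TT^2$ we get $|\int(R-R_k)\,dx|\le\|z_k-z\|^2+o(1)$, which gives (c).
\end{proof}

A stress that is constant in space has no divergence. By adding one, we can force the energy to grow.

\begin{lemma}\label{l:gap}
Let $(z,S)$ be a strict subsolution, and let $t_1,t_2,I,\eta$ be as in Lemma~\ref{l:pert}. There is a strict subsolution $(\tilde z,\tilde S)$, equal to $(z,S)$ for $t\notin[t_1,t_2]$, with $\tilde z$ in any prescribed neighbourhood of $z$ in $C_w$, such that
\[
\sup_I\,(e-\tilde\E)\le\tfrac{23}{24}\sup_I\,(e-\E)+\eta .
\]
\end{lemma}

\begin{proof}
Let $\kappa:=\eta/5$. The function $e-\G$ has a positive minimum on $[t_1,t_2]$. So Lemma~\ref{l:pert} gives a strict subsolution $(z',S')$, as close to $z$ as we wish, with $\|R'\|_1\le\kappa$ and $\E'\ge\E-\kappa$ on $I$.

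Let $\vartheta\in C_c((t_1,t_2);[0,1])$ be equal to $1$ on $I$, and put $g(t):=\vartheta(t)(e-\G')(t)/24$. The pair $(z',S'+g)$ is a subsolution with defect $R'+g$. It is strict, because $\G'+12g<e$. Applying Lemma~\ref{l:pert} to it, we get a strict subsolution $(\tilde z,\tilde S)$ such that, on $I$,
\[
\tilde\E\ge\E'+g-3\kappa\ge\E'+\tfrac1{24}(e-\E')-4\kappa .
\]
Thus $e-\tilde\E\le\frac{23}{24}(e-\E)+5\kappa$ on $I$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ci}}

\begin{proof}
Let $\mathscr X_0$ be the set of all $z$ with $z(0)=\bar z(0)$ which are the first component of a strict subsolution. Let $\mathscr X$ be its closure in $C_w$. The elements of $\mathscr X$ satisfy $\E\le e$, so $\mathscr X$ is a complete metric space for a suitable metric. The functionals
\[
J_n(z):=\sup_{1/n\le t\le n}\big(e(t)-\|z(t)\|^2\big),\qquad n\ge2,
\]
are bounded, non-negative and upper semicontinuous on $\mathscr X$. They are therefore of Baire class one, and the set $\mathscr Y$ of their common points of continuity is residual (see \cite[Chapter~7]{Oxt80}).

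Let $z\in\mathscr Y$, and choose $z^k\in\mathscr X_0$ converging to $z$. By Lemma~\ref{l:gap} there are $\tilde z^k\in\mathscr X_0$, also converging to $z$, with $J_n(\tilde z^k)\le\frac{23}{24}J_n(z^k)+\frac1k$. In the limit $J_n(z)\le\frac{23}{24}J_n(z)$, so $J_n(z)=0$. Hence $\|z(t)\|^2=e(t)$ for every $t>0$. Together with weak continuity, this gives the stated strong continuity.

Since $\|z^k(t)\|^2<e(t)=\|z(t)\|^2$, we have $z^k(t)\to z(t)$ strongly for every $t>0$. Consequently
\[
12\,\|R^k(t)\|_1\le e(t)-\|z^k(t)\|^2\to0 .
\]
By dominated convergence, $z$ solves \eqref{mom} and \eqref{ind}. Finally, $\mathscr Y$ is dense in $\mathscr X$ and does not contain $\bar z$. So $\mathscr Y$ is infinite, and $\bar z$ is a limit of its elements.
\end{proof}

\section{Application to the initial-value problem}\label{s:app}

We now apply Theorem~\ref{t:ci} to arbitrary initial data. For $z_0=(u_0,b_0)\in Z$ we write $\E_0:=\|z_0\|^2$.

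\begin{theorem}\label{t:exist}
Let $z_0\in Z$ and $\eps>0$. There is a continuous function $\varrho\colon[0,\infty)\to[0,\eps/2]$ with $\varrho(0)=0$ and the following property. For every continuous $e$ with $e(0)=\E_0$ and $e>\E_0+\varrho$ on $(0,\infty)$, the system \eqref{mom}--\eqref{div} has infinitely many weak solutions $z\in C([0,\infty);Z)$ with
\[
z(0)=z_0,\qquad\E(t)=e(t)\quad\text{for every }t\ge0 .
\]
In particular, $z_0$ admits infinitely many global weak solutions with $\E_0\le\E(t)\le\E_0+\eps$ for all $t$.
\end{theorem}

\begin{theorem}\label{t:wild}
There is a dense subset of $Z$ each element of which is the initial datum of infinitely many weak solutions in $C([0,\infty);Z)$ with constant energy, and of infinitely many with strictly decreasing energy.
\end{theorem}

\begin{remark}
The non-uniqueness in Theorem~\ref{t:exist} requires some excess of energy, as the datum $z_0=0$ shows. We leave open whether every datum has at least one weak solution with $\E\le\E_0$. We also do not claim that our solutions are bounded.
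\end{remark}

\begin{remark}
Let $\bar u$ be any smooth divergence-free field on $[0,\infty)\times\TT^2$ whose mean is constant in time. Let $\bar b$ be transported by $\bar u$ from any $b_0\in L^2_\sigma$. With $\bar S:=-\idiv\partial_t\bar u$ we obtain a subsolution, which is strict for large $e$. By Theorem~\ref{t:ci}, $(\bar u,\bar b)$ is a limit in $C_w$ of weak solutions with the same initial datum. So, for smooth velocities, the weak closure of the set of solutions obeys no constraint besides \eqref{ind}, \eqref{div} and the conservation of total momentum.
\end{remark}

To prove the theorems we need subsolutions with a small defect. For $v\in L^2_\sigma$, let $\nabla^sv$ be the symmetric gradient, and let $\Phi(v)\in[0,\infty]$ be the essential supremum of its operator norm. The functional $\Phi$ is convex and weakly lower semicontinuous. It satisfies $\|\nabla v\|\le C\Phi(v)$, and
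\[
|A:\nabla v|\le|A|\,\Phi(v)\qquad\text{for all traceless symmetric }A .
\]
We first show that $\Phi$ controls the induction equation.

\begin{lemma}\label{l:ind}
Let $u\in L^\infty(0,T;L^2_\sigma)$ with $\Phi(u)\in L^1(0,T)$, and let $b_0\in L^2_\sigma$. Then \eqref{ind} has exactly one weakly continuous solution $b\colon[0,T]\to L^2_\sigma$ with $b(0)=b_0$. It is strongly continuous, and
\begin{equation}\label{bid}
\|b(t)\|^2=\|b_0\|^2+2\int_0^t\!\!\int_{\TT^2}b\cdot\nabla^su\,b\,dx\,ds .
\end{equation}
If $u^k\to u$ in $L^1(0,T;H^1)$, with $u^k$ bounded in $L^\infty(0,T;L^2_\sigma)$ and $\Phi(u^k)$ bounded in $L^1(0,T)$, then the corresponding solutions converge to $b$ in $C([0,T];L^2)$.
\end{lemma}

\begin{proof}
A solution with zero datum has the form $\nabla^\perp\psi$, where $\psi\in L^\infty_tH^1$ has zero mean and $\partial_t\psi=-u\cdot\nabla\psi\in L^1_tL^{3/2}$. Multiplying by $\psi\in L^\infty_tL^3$ gives $\psi=0$. This proves uniqueness.

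Suppose that $b_0$ is bounded. Mollify $u$ in space, which does not increase $\Phi(u)$. Along trajectories $\frac{d}{dt}|b|^2=2b\cdot\nabla^su\,b$, so
\begin{equation}\label{grow}
\|b(t)\|_{L^q}\le\|b_0\|_{L^q}\exp\int_0^t\Phi(u)\,ds,\qquad q=2,\infty .
\end{equation}
A weak limit is a bounded solution of $\partial_tb+u\cdot\nabla b=b\cdot\nabla u$ which satisfies \eqref{grow}. Since $b$ is bounded and $u\in L^1_tH^1$, the commutator lemma \cite[Lemma~II.1]{DL89} gives \eqref{bid}, and hence strong continuity. General data are reached by linearity and \eqref{grow} with $q=2$.

For the same reason it suffices to prove stability for bounded $b_0$. The solutions $b^k$ are then uniformly bounded. By uniqueness they converge to $b$ weakly in $L^2$, uniformly in $t$. Put $\omega:=b^k-b$. Subtracting the identities \eqref{bid}, we get
\begin{align*}
\|\omega(t)\|^2={}&-2\langle b(t),\omega(t)\rangle\\
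&+2\int_0^t\!\!\int_{\TT^2}\Big(b^k\cdot\nabla^s(u^k-u)\,b^k+2\,\omega\cdot\nabla^su\,b+\omega\cdot\nabla^su\,\omega\Big)\,dx\,ds\\
\le{}&o(1)+2\int_0^t\Phi(u)\|\omega\|^2\,ds,
\end{align*}
with $o(1)$ uniform in $t$. Gronwall's lemma concludes the proof.
\end{proof}

Next we solve MHD with a damping given by a small multiple of the subdifferential of $\Phi$.

\begin{lemma}\label{l:damped}
Let $z_0\in Z$ and $\delta_0\in(0,1]$. There are a non-decreasing function $\delta\colon(0,\infty)\to(0,\delta_0]$ with $\delta(0+)=0$ and a map $z\in C([0,\infty);Z)$ with $z(0)=z_0$ such that $\E\le\E_0$, $\Phi(u)\in L^1(0,\infty)$, equation \eqref{ind} holds, and
\begin{equation}\label{damped}
\partial_tu+\div(u^2-b^2+\nu)+\nabla p=0 .
\end{equation}
Here $\nu(t)$ is a weakly-$*$ measurable family of measures with values in the traceless symmetric matrices, of total variation at most $\delta(t)$.
\end{lemma}

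\begin{proof}
\emph{Step 1: approximation.} Let $P_n$ be the orthogonal projection of $L^2_\sigma$ onto the space $U_n$ of divergence-free trigonometric polynomials of degree at most $n$. Mollifying the seminorm $\Phi$ on $U_n$, we obtain a smooth, even, convex function $\Phi_n$ with $|\Phi_n-\Phi|\le1/(2n)$. For $v,\varphi\in U_n$ it satisfies
\[
|\langle\nabla\Phi_n(v),\varphi\rangle|\le\Phi(\varphi),\qquad\langle\nabla\Phi_n(v),v\rangle\ge\Phi_n(v)-\Phi_n(0)\ge\big(\Phi(v)-\tfrac1n\big)_+ .
\]
For a measurable $\delta$ with values in $[0,1]$, we look for $u_n(t)\in U_n$ with $u_n(0)=P_nu_0$ and
\[
\frac d{dt}\langle u_n,\varphi\rangle=\int_{\TT^2}(u_n\otimes u_n-b_n\otimes b_n):\nabla\varphi\,dx-\delta(t)\langle\nabla\Phi_n(u_n),\varphi\rangle\qquad\forall\varphi\in U_n .
\]
Here $b_n:=(X^n_t)_*b_0$, and $X^n$ is the flow of $u_n$. The magnetic term equals $\int(\nabla X^nb_0\otimes\nabla X^nb_0):\nabla\varphi(X^n)\,da$. So we have a locally Lipschitz ordinary differential equation for $(u_n,X^n-\id)$ in $U_n\times C^1(\TT^2;\RR^2)$. Its solution is global, because by \eqref{bid}
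\begin{equation}\label{en}
\frac d{dt}\E_n=-2\delta\,\langle\nabla\Phi_n(u_n),u_n\rangle\le-2\delta\,\big(\Phi(u_n)-\tfrac1n\big)_+ .
\end{equation}

\emph{Step 2: choice of $\delta$.} For $\varphi\in U_n\times U_m$ the equations give
\[
\Big|\frac d{dt}\langle z_n,\varphi\rangle\Big|\le C(1+\E_0)\|\nabla\varphi\|_{L^\infty}.
\]
Take $\varphi=(P_{\min\{n,m\}}u_0,P_mb_0)$ and use $\E_n(t)\ge2\langle z_n(t),\varphi\rangle-\|\varphi\|^2$. This gives
\[
\E_n(0)-\E_n(t)\le\|z_0-P_mz_0\|^2+C_mt,
\]
where $C_m$ depends on $z_0$ but not on $n$ or $\delta$. Hence there are times $t_1>t_2>\dots\to0$, independent of $n$ and $\delta$, with $\E_n(0)-\E_n(t_k)\le4^{-k}$. Set $\delta:=2^{-k}\delta_0$ on $(t_{k+1},t_k]$ and $\delta:=\delta_0$ on $(t_1,\infty)$. Summing \eqref{en} over these intervals, we find
\begin{equation}\label{strain}
\int_0^T\Phi(u_n)\,dt\le\frac{1+\E_0}{\delta_0}+\frac Tn\qquad\text{for all }T>0 .
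\end{equation}

\emph{Step 3: the limit.} Along a subsequence, $z_n\to z$ in $C_w$, and the monotone functions $\E_n$ converge pointwise to some $\E_\infty$. Put
\[
\gamma(t):=\E_\infty(t)-\E(t)=\lim_n\|z_n(t)-z(t)\|^2 .
\]
By lower semicontinuity, \eqref{en} and \eqref{strain}, we have $\Phi(u)\in L^1(0,\infty)$ and
\begin{equation}\label{up}
\E(t)+\gamma(t)\le\E_0-2\int_0^t\delta\,\Phi(u)\,ds .
\end{equation}
On bounded time intervals, $u_n$ is bounded in $L^1_tH^1$ and converges in $C_tH^{-1}$. It therefore converges in $L^1_tL^2$, and \eqref{ind} passes to the limit. In the momentum equation we obtain
\[
\Big|\int_0^\infty\!\!\int_{\TT^2}\big(u\cdot\partial_t\varphi+(u\otimes u-b\otimes b):\nabla\varphi\big)\,dx\,dt\Big|\le\int_0^\infty(\delta+\gamma)\,\Phi(\varphi)\,dt
\]
for all divergence-free $\varphi\in C_c^\infty((0,\infty)\times\TT^2)$. By the Hahn--Banach and Riesz theorems, \eqref{damped} holds with measures $\nu(t)$ of total variation at most $\delta(t)+\gamma(t)$.

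\emph{Step 4: $\gamma$ vanishes.} Mollify \eqref{damped} in space with an even kernel, and multiply by the mollification of $u$. The stress is then paired with the symmetric gradient of a double mollification of $u$. This gradient has operator norm at most $\Phi(u)$, and it converges a.e.\ to $\nabla^su$. Moreover $\int u\cdot\nabla^su\,u\,dx=0$ for a.e.\ $t$. By dominated convergence,
\[
\|u(t)\|^2\ge\|u_0\|^2-2\int_0^t\!\!\int_{\TT^2}b\cdot\nabla^su\,b\,dx\,ds-2\int_0^t(\delta+\gamma)\,\Phi(u)\,ds .
\]
Adding \eqref{bid}, we get
\begin{equation}\label{down}
\E(t)\ge\E_0-2\int_0^t(\delta+\gamma)\,\Phi(u)\,ds .
\end{equation}
By \eqref{up} and \eqref{down}, $\gamma(t)\le2\int_0^t\gamma\,\Phi(u)\,ds$, so $\gamma=0$. Equality then holds in \eqref{up}. Thus $\E$ is continuous, and $z$ is strongly continuous.
\end{proof}

It remains to smooth the velocity while keeping \eqref{ind} exact.

\begin{lemma}\label{l:sub}
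For all $z_0\in Z$ and $\eps>0$ there is a subsolution $(\bar z,\bar S)$ with $\bar z\in C([0,\infty);Z)$ and $\bar z(0)=z_0$, whose generalized energy satisfies $\bar\G(0+)=\E_0$ and $\bar\G\le\E_0+\eps$.
\end{lemma}

\begin{proof}
Take $z,\delta,\nu$ from Lemma~\ref{l:damped}, and put $F:=u^2-b^2\in C([0,\infty);L^1)$. Let $(\chi_k)_{k\ge1}$ be a smooth, locally finite partition of unity on $(0,\infty)$, with compact supports. Let $\omega_k$ be space-time mollifiers of radii $\ell_k\le\frac12\min\operatorname{supp}\chi_k$, to be chosen. Define
\[
\bar u:=\sum_k\chi_k\,(u*\omega_k),\qquad\bar S:=\sum_k\chi_k\,\big((F+\nu)*\omega_k\big)-\sum_k\chi_k'\,\idiv(u*\omega_k-u).
\]
The mean of $u$ is constant in time and $\sum_k\chi_k'=0$. So $\bar u$ and $\bar S$ are well defined and smooth for $t>0$, and $\partial_t\bar u+\div\bar S$ is a gradient.

Let $u^k:=u+\sum_{j\le k}\chi_j(u*\omega_j-u)$, and let $b^k$ be the solution of \eqref{ind} with velocity $u^k$ and datum $b_0$. Thus $(u^0,b^0)=z$. We choose $\ell_k$ inductively, so small that for all $t$
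\begin{multline*}
\|u^k-u^{k-1}\|+\|b^k-b^{k-1}\|\\
+\|\chi_k(F*\omega_k-F)\|_1+\|\chi_k'\idiv(u*\omega_k-u)\|_1\le2^{-k}\delta_0 .
\end{multline*}
This is possible for the terms not involving $b^k$, because $z$ is strongly continuous. For $b^k-b^{k-1}$ we use Lemma~\ref{l:ind} on an interval $[0,T]$ containing $\operatorname{supp}\chi_k$. For $t\ge T$ this difference solves \eqref{ind} with velocity $u^{k-1}$. By \eqref{grow}, its norm then grows at most by the finite factor $\exp\int_0^\infty\Phi(u^{k-1})\,dt$.

The sequence $(u^k,b^k)$ converges in $Z$, uniformly in $t$, to some $\bar z=(\bar u,\bar b)\in C([0,\infty);Z)$. We have $\bar z(0)=z_0$ and $\|\bar z-z\|\le\delta_0$. The limit solves \eqref{ind}. By the uniqueness in Lemma~\ref{l:ind}, $\bar b$ is transported by the flow of $\bar u$ for positive times. So $(\bar z,\bar S)$ is a subsolution, and its defect satisfies
\[
\|\bar R(t)\|_1\le\delta(2t)+\big(\|\bar z(t)\|+\|z(t)\|\big)\|\bar z(t)-z(t)\|+\delta_0\sum_{k\,:\,t\in\operatorname{supp}\chi_k}2^{-k}.
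\]
The right-hand side is at most $C(1+\|z_0\|)\delta_0$, and it tends to $0$ as $t\to0$. Since $\E\le\E_0$, it suffices to take $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Apply Lemma~\ref{l:sub} with $\eps/2$, and put $\varrho:=(\bar\G-\E_0)_+$ and $\varrho(0):=0$. The subsolution is strict for every $e$ as in the statement, so Theorem~\ref{t:ci} applies. For the last assertion take $e(t)=\E_0+\varrho(t)+\frac{\eps t}{2(1+t)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wild}]
Fix $z_0\in Z$ and $\eps>0$, and let $(z^0,S^0)$ be the subsolution given by Lemma~\ref{l:sub}. It is strict for the constant $e:=\E_0+2\eps$. Choose $t_0>0$ with
\[
\|z^0(t_0)-z_0\|^2\le\eps,\qquad\|z^0(t_0)\|^2\ge\E_0-\eps .
\]
We define strict subsolutions $(z^k,S^k)$ inductively. To pass from $k$ to $k+1$, apply Lemma~\ref{l:gap} with $I=\{t_0\}$, $\eta=2^{-k}$ and the interval $|t-t_0|\le2^{-k-1}t_0$. We take $z^{k+1}$ within distance $2^{-k}$ of $z^k$ in the complete metric space $\mathscr X$, and such that
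\[
|\langle z^{k+1}(t_0)-z^k(t_0),z^j(t_0)\rangle|\le2^{-k}\eps\qquad\text{for all }j\le k .
\]
Then $\|z^k(t_0)\|^2\to e$, and $z^k$ converges in $C_w$ to some $z^\infty$. The state $z_*:=z^\infty(t_0)$ satisfies $\|z_*\|^2\le e$ and
\[
\langle z_*,z^j(t_0)\rangle\ge\|z^j(t_0)\|^2-2^{1-j}\eps\qquad\text{for all }j\ge0 .
\]
Letting $j\to\infty$ gives $\|z_*\|^2=e$. Taking $j=0$ gives $\|z_*-z^0(t_0)\|^2\le7\eps$. Hence $\|z_*-z_0\|\le4\sqrt\eps$, and the states $z_*$ obtained in this way are dense in $Z$.

Near each time $t>t_0$ the sequence $(z^k,S^k)$ is eventually constant. So, after translating time by $t_0$, its limit is a strict subsolution with initial datum $z_*$. Since $e=\|z_*\|^2$, Theorem~\ref{t:ci} yields infinitely many solutions in $C([0,\infty);Z)$ with datum $z_*$ and constant energy.

The generalized energy $\G$ of the translated subsolution is continuous and less than $e$ on $(0,\infty)$, and it is at most $e-\eps$ for $t\ge t_0$. Therefore $m(t):=e-\sup_{s\ge t}\G(s)$ is positive, bounded, continuous and non-decreasing on $(0,\infty)$. The profile
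\[
\tilde e(t):=e-\frac{t}{1+t}\,m(t),\qquad\tilde e(0):=e,
\]
is continuous and strictly decreasing, and $\tilde e>\G$ on $(0,\infty)$. A second application of Theorem~\ref{t:ci} gives infinitely many solutions with datum $z_*$ and energy $\tilde e$.
\end{proof}

\begin{thebibliography}{CGSW15}

\bibitem[Adm26]{Adm26}
\emph{Global existence of admissible weak solutions for the incompressible Euler equations}, preprint (2026), arXiv:2612.15427.

\bibitem[BBV20]{BBV20}
R.~Beekie, T.~Buckmaster, and V.~Vicol, \emph{Weak solutions of ideal MHD which do not conserve magnetic helicity}, Ann. PDE \textbf{6} (2020), Paper No.~1.

\bibitem[BDS11]{BDS11}
Y.~Brenier, C.~De~Lellis, and L.~Sz\'ekelyhidi, Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. \textbf{305} (2011), 351--361.

\bibitem[BLN15]{BLN15}
A.~C. Bronzi, M.~C. Lopes~Filho, and H.~J. Nussenzveig~Lopes, \emph{Wild solutions for 2D incompressible ideal flow with passive tracer}, Commun. Math. Sci. \textbf{13} (2015), 1333--1343.

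\bibitem[CGSW15]{CGSW15}
G.~Crippa, N.~Gusev, S.~Spirito, and E.~Wiedemann, \emph{Non-uniqueness and prescribed energy for the continuity equation}, Commun. Math. Sci. \textbf{13} (2015), 1937--1947.

\bibitem[CZZ26]{CZZ26}
A.~Cheskidov, Z.~Zeng, and D.~Zhang, \emph{Admissible solutions of the Euler equations}, preprint (2026), arXiv:2610.22491.

\bibitem[DL89]{DL89}
R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem[DS09]{DS09}
C.~De~Lellis and L.~Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009), 1417--1436.

\bibitem[DS10]{DS10}
C.~De~Lellis and L.~Sz\'ekelyhidi, Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 225--260.

\bibitem[EPP25]{EPP25}
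A.~Enciso, J.~Pe\~nafiel-Tom\'as, and D.~Peralta-Salas, \emph{H\"older continuous dissipative solutions of ideal MHD with nonzero helicity}, preprint (2025).

\bibitem[FL18]{FL18}
D.~Faraco and S.~Lindberg, \emph{Magnetic helicity and subsolutions in ideal MHD}, preprint (2018), arXiv:1801.04896.

\bibitem[FLS21]{FLS21}
D.~Faraco, S.~Lindberg, and L.~Sz\'ekelyhidi, Jr., \emph{Bounded solutions of ideal MHD with compact support in space-time}, Arch. Ration. Mech. Anal. \textbf{239} (2021), 51--93.

\bibitem[FLS24]{FLS24}
D.~Faraco, S.~Lindberg, and L.~Sz\'ekelyhidi, Jr., \emph{Magnetic helicity, weak solutions and relaxation of ideal MHD}, Comm. Pure Appl. Math. \textbf{77} (2024), 2387--2412.

\bibitem[Oxt80]{Oxt80}
J.~Oxtoby, \emph{Measure and category}, second ed., Graduate Texts in Mathematics, vol.~2, Springer-Verlag, 1980.

\bibitem[Sch88]{Sch88}
P.~G. Schmidt, \emph{On a magnetohydrodynamic problem of Euler type}, J. Differential Equations \textbf{74} (1988), 318--335.

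\bibitem[SW12]{SW12}
L.~Sz\'ekelyhidi, Jr. and E.~Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. \textbf{206} (2012), 333--366.

\bibitem[Wie11]{Wie11}
E.~Wiedemann, \emph{Existence of weak solutions for the incompressible Euler equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 727--730.

\end{thebibliography}

\end{document}
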